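# Phase diagram of a dilute Heisenberg magnet with competing interactions: proof of ferromagnetism and of its reentrant loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study three-dimensional classical Heisenberg magnets with quenched site dilution and prove two results in the thermodynamic limit. First, the dilute ferromagnet on the simple cubic lattice is magnetized at low temperatures for every concentration $x$ above the percolation threshold. Second, a dilute magnet with competing bilinear exchange on a decorated cubic lattice is reentrant. Its undiluted ground state is ferromagnetic. When diluted, it is paramagnetic at high temperatures, ferromagnetic at intermediate temperatures, and unmagnetized at all sufficiently low temperatures. The cold phase of this model is a paramagnet. We do not prove spin glass order, and we do not treat the simple cubic lattice with antiferromagnetic second neighbors.

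## I. Introduction

In dilute alloys such as Fe$_x$Au$_{1-x}$ and Eu$_x$Sr$_{1-x}$S, the magnetization that appears on cooling can disappear on further cooling [1]. Niidera, Abiko and Matsubara asked whether site dilution and competing short-range exchange suffice to produce this reentrance [2]. Their simulations of a Heisenberg model, on lattices of side at most 48, indicated that they do, with a spin glass as the cold phase. They left open why the magnetization is lost. One proposal, due to Saslow and Parker [3], is the freezing of locally canted spins of the kind described by Villain [4].

A proof meets a basic obstacle: to our knowledge, even the ferromagnetic (FM) phase has not been established for a quenched dilute classical Heisenberg magnet. Dilution destroys the reflection positivity used for the pure model [5], and Balaban's expansion [6] concerns uniform couplings. Order on percolation clusters is known for XY spins [7], and inhomogeneous couplings can be handled for Heisenberg spins with an easy plane [8]. Recent quantum results cover uniform ferromagnets [9] and nearly uniform antiferromagnets [10]. The latter work excludes both positive temperatures in three dimensions and the classical Heisenberg model.

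Reentrance on decorated lattices is an old idea for Ising spins [11]. The closest rigorous result with quenched disorder is Pei's computer-assisted proof for a $\pm J$ Ising model on a decorated square lattice, whose cold phase is also paramagnetic [12]. Like that construction, ours places frustrated units in series.

Here we prove FM order for isotropic Heisenberg spins at every supercritical concentration (Theorem 1). We then prove that vacancies and competing exchange can produce reentrance in three dimensions (Theorem 2). The loss of magnetization seen numerically in Ref. [2] thus becomes a theorem, on a different lattice, with an explicit mechanism.

Section II defines the models and Sec. III treats $T=0$. Section IV proves FM order, and Sec. V analyzes the frustrated model at $T>0$. Section VI assembles the phase diagram, and Sec. VII lists what remains open.

## II. Model

All spins are unit vectors in $\mathbb R^3$. We use a cubic box of side $L$, with free or periodic boundaries, and call its sites *corners*. Dilutable sites are occupied ($x_i=1$) independently with probability $x$. Let $x_{\rm p}$ be the nearest-neighbor site percolation threshold of $\mathbb Z^3$. We write $\langle\cdot\rangle$ and $[\cdot]$ for thermal and sample averages, and $\beta=1/T$. The order parameter is

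$$m_L^2=N^{-2}\Big[\Big\langle\Big|\sum_i x_i\mathbf S_i\Big|^2\Big\rangle\Big],$$

where the sum runs over all $N$ sites.

**Model A** is the Hamiltonian of Ref. [2],

$$H=-J_1\sum_{\rm nn}x_ix_j\,\mathbf S_i\cdot\mathbf S_j+J_2\sum_{\rm nnn}x_ix_j\,\mathbf S_i\cdot\mathbf S_j ,\qquad J_1>0. \tag{1}$$

We treat it for $J_2\le0$ only.

**Model B** is frustrated. Each bond of the box is replaced by a chain of $n$ *links*, with a spin at each of the $n-1$ joints. A link with end spins $\mathbf S,\mathbf S'$ carries two *bridge* spins $\mathbf w_1,\mathbf w_2$ and an even number $k$ of antiferromagnetic *pairs* $\mathbf u_\alpha,\mathbf u'_\alpha$:

$$\begin{aligned}H_{\rm link}={}&-7J\,\mathbf S\cdot\mathbf S'-J(x_1\mathbf w_1+x_2\mathbf w_2)\cdot(\mathbf S+\mathbf S')\\&+\sum_{\alpha=1}^{k}\Big\{\mathbf u_\alpha\cdot\mathbf u'_\alpha-(-1)^\alpha\epsilon\,(\mathbf u_\alpha+\mathbf u'_\alpha)\cdot(\mathbf S-\mathbf S')\Big\}.\end{aligned}\tag{2}$$

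Here $J=k\epsilon^2/8$, and $\epsilon\in(0,1)$ is an absolute constant fixed in Sec. V A. Corners and bridges are diluted, and a vacant corner has $\mathbf S=0$. Joints and pairs are always occupied. All couplings are bilinear, isotropic and of finite range.

## III. Magnetic phase at $T=0$

We first minimize the energy of one link at fixed end spins. Put $c=\mathbf S\cdot\mathbf S'$, $s=|\mathbf S+\mathbf S'|$ and $d=|\mathbf S-\mathbf S'|$.

A pair with total spin of length $P\in[0,2]$ has minimal energy $P^2/2-\epsilon Pd-1$. This is least at $P=\epsilon d$, so the $k$ pairs contribute $8Jc$ plus a constant. Each occupied bridge contributes $-Js$. Since $s^2=2+2c$, the link energy is

$$E(c)=J\big\{s^2/2-(x_1+x_2)s\big\}+\text{const},\tag{3}$$

with a unique minimum at $s=x_1+x_2$.

A link with both bridges therefore aligns its ends. At $x=1$, every ground state has all corner, joint and bridge spins parallel and all pair moments zero, so it is ferromagnetic.

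A link with exactly one bridge prefers an angle of $120^\circ$. We call it *canted*. Each link is canted with probability $2x(1-x)$.

## IV. Ferromagnetic order at finite temperatures

Call a positive function of the spins *admissible* if it is a power series in the products $\mathbf S_i\cdot\mathbf S_j$ whose coefficients are nonnegative and summable. Products of admissible functions are admissible.

**Theorem 1.** *Let $x_->x_{\rm p}$ and $n\ge1$. Divide every bond into $n$ links, allow any finite number of further spins, and occupy the corners with probability $x\ge x_-$. Call a link strong if both corners of its bond are occupied. Suppose the Gibbs weight is*

$$\exp\Big(K\sum_{\rm strong}\mathbf S_i\cdot\mathbf S_{i'}\Big)\,U,\tag{4}$$

*where $U$ is admissible and may depend on the sample in any way. There are $K_0,c_0>0$, depending only on $x_-$ and $n$, such that for $K\ge K_0$*

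$$\liminf_{L\to\infty}L^{-6}\Big[\Big\langle\Big|\sum_{\rm corners}x_i\mathbf S_i\Big|^2\Big\rangle\Big]\ge c_0 .$$

All correlations $\langle\mathbf S_i\cdot\mathbf S_j\rangle$ are nonnegative under (4), because every monomial in the spin components has a nonnegative integral. We may therefore thin the occupied corners to density $x_-$ and move the surplus couplings, and any wrap-around couplings, into $U$. Below, $\mathbb P$ is the joint law of the sample, the spins and the auxiliary variables.

The strategy is as follows. Given the spin components along an axis, the azimuthal angles form an XY model [13]. Their gradient obeys a Gaussian bound, whatever those components are. The bound controls spins that stay away from the poles of the axis. We use many axes, so that order on one scale supplies two usable axes on the next.

The Gaussian bound is a Fourier positivity argument of a standard kind [14]. The blocking resembles that of Ref. [15], and the tree counting resembles that of Ref. [16]. Reference [10] also combines a bound on spin currents with an induction on scales.

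### A. Coarse lattice

Tile space by cells of side $R$, indexed by $y\in\mathbb Z^3$. Let $y^+$ be the union of the 27 cells around and including $y$. Call $y$ *regular* if:

- $y^+$ lies in the box;
- an occupied path crosses the cell $y$;
- all occupied paths in $y^+$ of diameter at least $R-1$ are connected within $y^+$.

We use the standard fact that, for $x_->x_{\rm p}$, the last two conditions hold with probability tending to 1 as $R\to\infty$ [17]. Cells with disjoint $y^+$ are independent.

In each regular cell choose a corner on a crossing path, and denote its spin by $\mathbf S_y$. Join the chosen corners of adjacent regular cells by a self-avoiding path of strong links inside one of the two sets $y^+$. With $\ell=162R^3n$, each path has at most $\ell$ links, and each link lies on at most $\ell$ paths. All these choices depend on the sample only.

### B. Angles about a fixed axis

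Fix the sample and a unit vector $\nu$. Write $\mathbf S_i\cdot\nu=\sigma_iz_i$ with $z_i\ge0$ and $\sigma_i=\pm1$. Let $r_i=(1-z_i^2)^{1/2}$, and let $\theta_i$ be the azimuth about $\nu$. Then

$$\mathbf S_i\cdot\mathbf S_j=z_iz_j\sigma_i\sigma_j+r_ir_j\cos(\theta_i-\theta_j).$$

Given $z$, the weight is $U_1\prod_e e^{\kappa_e\cos(\theta_{i'}-\theta_i)}$. The product is over strong links $e=(i,i')$, and $\kappa_e=Kr_ir_{i'}$. The factor $U_1(\sigma,\theta)$ is positive and has nonnegative Fourier coefficients, so it is positive definite.

By the Hartman–Watson theorem [18], there is a probability law $\omega_\kappa$ on $(0,\infty)$ with $\int e^{-l^2t/2}\omega_\kappa(dt)=I_l(\kappa)/I_0(\kappa)$ for integers $l\ge0$. Hence

$$\frac{e^{\kappa\cos\phi}}{I_0(\kappa)}=\int\omega_\kappa(dt)\sum_{l\in\mathbb Z}e^{-l^2t/2+il\phi}=\int\omega_\kappa(dt)\sqrt{\frac{2\pi}{t}}\sum_{a\in\phi+2\pi\mathbb Z}e^{-a^2/2t}.$$

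We regard $t_e$ and $a_e$ as additional random variables.

By the middle expression, the law of $t$ given $z$ has a density with respect to $\prod\omega_{\kappa_e}$ that is nonincreasing in each $t_e$. Harris's inequality then gives, for any $\tau>0$ and any set $F$ of strong links,

$$\mathbb P(t_e>\tau\ \forall e\in F\mid z)\le\prod_{e\in F}\omega_{\kappa_e}(t>\tau)\le\prod_{e\in F}\frac{1-I_1(\kappa_e)/I_0(\kappa_e)}{1-e^{-\tau/2}}.\tag{5}$$

Each factor tends to zero as $\kappa_e\to\infty$.

Given $z$ and $t$, the triple $(\sigma,\theta,a)$ ranges over the abelian group $\Gamma$ defined by $a_e\equiv\theta_{i'}-\theta_i\pmod{2\pi}$. Its density with respect to Haar measure is proportional to

$$U_1e^{-Q/2},\qquad Q=\sum_e a_e^2/t_e .$$

We shall use twice that a continuous, integrable, positive definite function on $\Gamma$ has a nonnegative Fourier transform.

**Marking the vortices.** Call $y$ *unblocked* if it is regular and $t_e\le\tau$ on all paths starting at $y$. For adjacent unblocked $y,y'$, let $a_0(y,y')$ be the oriented sum of $a_e$ along their path. The Schwarz inequality gives

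$$\|a_0\|^2\le\ell^2\tau Q.\tag{6}$$

A plaquette $p$ with four unblocked vertices has an integer vorticity $q_p=(2\pi)^{-1}\sum_{\partial p}a_0$, and $\sum_pq_p^2\le\|a_0\|^2$. With $\mu=1/(8\ell^2\tau)$ we can thus write

$$e^{-Q/2}=e^{-Q/4}\,e^{-Q'}\prod_pe^{-\mu q_p^2},$$

where $Q'\ge Q/8$ is a quadratic form.

Let $s_0=\sum_{q\ne0}e^{-\mu q^2}$, and take $\tau$ so small that $s_0\le1/2$. Split

$$e^{-\mu q^2}=(1-s_0)\delta_{q,0}+\rho(q).$$

Then $\rho\ge0$, and its Fourier transform lies in $[0,2s_0]$. So both $\rho$ and $2s_0\delta_{q,0}-\rho$ are positive definite.

*Mark* each $p$ independently with probability $\rho(q_p)e^{\mu q_p^2}$. Unmarked plaquettes have $q_p=0$. Let $Z(D)$ be the total weight of the marked set $D$. Positive definiteness gives $Z(D)\le\frac{2s_0}{1-s_0}Z(D\setminus p)$ for $p\in D$. Therefore

$$\mathbb P(F\subset D\mid z,t)\le(4s_0)^{|F|}.\tag{7}$$

**Gaussian bound.** Let $\mathcal F$ denote the data $(z,t,D)$. Given $\mathcal F$, the density is proportional to $e^{-Q/4}G$, where $G\ge0$ is integrable and positive definite. For real $g_e$,

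$$e^{g\cdot a-Q(a)/4}=e^{\sum t_eg_e^2}\,e^{-Q(a-2tg)/4}.$$

Shifting the Gaussian only multiplies its Fourier modes by phases, and each mode has a nonnegative integral against $G$. Thus

$$\mathbb E(e^{g\cdot a}\mid\mathcal F)\le e^{\sum t_eg_e^2}.$$

Now let $Y_1,\dots,Y_f$ be linear functions on a subspace that contains $a$ almost surely. Suppose that they and the subspace are determined by $\mathcal F$, and that $\sum Y_i^2\le vQ$ there. Each signed sum $\sum\pm Y_i$ equals some $g\cdot a$ with $\sum t_eg_e^2\le fv$. Chernoff's bound and a sum over the signs yield, for $u>0$,

$$\mathbb P(|Y_i|>u\ \forall i\mid\mathcal F)\le\big(2e^{-u^2/4v}\big)^f.\tag{8}$$

### C. Blocking

Keep $\nu$ fixed. For each level $j$ we construct a set of *open* sites in $\mathbb Z^3$, angles $\theta_j$ on these sites, and real gradients $a_j$ on the edges between them. They satisfy:

- $a_j(y,y')\equiv\theta_j(y')-\theta_j(y)\pmod{2\pi}$;
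- $a_j$ sums to zero around each plaquette of open sites.

At level 0, a site is open if it is unblocked and is not a vertex of a marked plaquette. The angle $\theta_0(y)$ is the azimuth of $\mathbf S_y$.

Let $\lambda$ be a large integer and $\Lambda=27\lambda^3$. A site $b$ of level $j+1$ represents the block $B(b)=\lambda b+\{0,\dots,\lambda-1\}^3$ of level-$j$ sites. Let $\mathcal N(b)$ be the union of the 27 blocks around and including it. Distances are in the maximum norm.

Declare $b$ open if the non-open sites of $\mathcal N(b)$ have diameter at most 4. Let $X(b)$ be the smallest box containing them, possibly empty, and put $A(b)=B(b)\setminus X(b)$.

In three dimensions, a large box with a small box removed is connected and simply connected. So $a_j$ is the gradient of a real function $\varphi_b$ on $\mathcal N(b)\setminus X(b)$.

If $b'$ is also open and $B(b')\subset\mathcal N(b)$, then $A(b')$ lies in the domain of $\varphi_b$. Indeed, if $X(b)$ meets $B(b')$, all its sites lie within distance 4 of $B(b')$, and so $X(b)\subset X(b')$.

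Write $\overline\varphi_A$ for the mean of $\varphi$ over $A$. For adjacent open $b,b'$ define

$$a_{j+1}(b,b')=\overline{(\varphi_b)}_{A(b')}-\overline{(\varphi_b)}_{A(b)},\qquad \theta_{j+1}(b)=\theta_j(y)-\varphi_b(y)+\overline{(\varphi_b)}_{A(b)} .$$

Modulo $2\pi$, the second expression does not depend on $y\in\mathcal N(b)\setminus X(b)$. The set $A(b)\cup A(b')$ is connected, so any potential for $a_j$ on it gives the same $a_{j+1}(b,b')$. A single $\varphi_b$ therefore serves all four edges of a plaquette at $b$, and both properties pass to level $j+1$.

For $y\in\mathcal N(b)\setminus X(b)$, the distance on the circle satisfies

$$|\theta_{j+1}(b)-\theta_j(y)|\le\Lambda\max_{\mathcal N(b)}|a_j|.\tag{9}$$

Blocking contracts the gradient. Let $\Sigma$ be the sum of $|a_j|$ over the edges inside $A(b)\cup A(b')$. Of the $\lambda^2$ lattice lines running through both blocks, at most 50 meet $X(b)\cup X(b')$. If the two means are restricted to the other lines, they differ by at most $\Sigma/(\lambda^2-50)$. The restriction changes each mean by at most $50\lambda\Sigma/(\lambda^3-125)$, because the oscillation of the potential is at most $\Sigma$.

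Hence $|a_{j+1}(b,b')|\le C\lambda^{-2}\Sigma$. Since $\Sigma$ has at most $6\lambda^3$ terms and each edge occurs for at most six pairs $b,b'$, we get $\|a_{j+1}\|^2\le(C'/\lambda)\|a_j\|^2$ with an absolute constant $C'$. Fix $\lambda$ so that $C'/\lambda\le1/16$. By (6),

$$\|a_j\|^2\le16^{-j}\ell^2\tau Q.\tag{10}$$

The open sets are determined by $\mathcal F$. Each $a_j$ is linear on the subspace where $q_p=0$ for unmarked $p$, and (10) holds on that whole subspace. So (8) applies to $a_j$.

### D. Bad sites are rare

Fix a finite set $\mathcal A$ of axes such that every unit vector is within $1/100$ of one of them. Perform the construction for each $\nu\in\mathcal A$, drawing the auxiliary variables independently given the spins. Put

$$\delta=\frac1{1600\Lambda^2},\qquad\Delta=16\Lambda\delta=\frac1{100\Lambda}.$$

A level-0 site $y$ is *faulty* if it is irregular or if, for some axis, one of the following holds:

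- (a) a link on a path at $y$ has $r_ir_{i'}\ge1/4$ and $t_e>\tau$;
- (b) a link on a path at $y$ has $t_e\le\tau$ and $|a_e|>\delta/\ell$;
- (c) $y$ is a vertex of a marked plaquette.

A site $b$ of level $j+1$ is faulty if, for some axis, an edge between open sites of $\mathcal N(b)$ has $|a_j|>2^{-j}\delta$.

**Lemma 1.** *For every $\eta>0$ one can choose $R$, then $\tau$, then $K_0$, with the following property. For $K\ge K_0$, every $j$, and every finite set $F$ of level-$j$ sites,*

$$\mathbb P(\text{all sites of }F\text{ are faulty})\le\eta^{4^j|F|}.$$

*For $j=0$ we require that $y^+$ lie in the box for all $y\in F$.*

*Proof.* Classify faults by type and axis. The number $C_1$ of classes is an absolute constant, and some class accounts for at least $|F|/C_1$ sites. Choosing the class and these sites costs a factor of at most $C_12^{|F|}$. It therefore suffices to prove the bound for a single class, with arbitrarily small $\eta$.

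Irregularity has a fixed range of dependence, so it is handled by taking $R$ large. This fixes $\ell$.

In each other class, a site has boundedly many possible causes (links, plaquettes or edges), and each cause affects boundedly many sites. The bounds depend only on $\ell$ and $\lambda$. So it is enough to bound the joint probability of distinct, prescribed causes. The factor per cause is:

- $2e^{-\delta^2/4\ell^2\tau}$ for (b), by (8);
- $4s_0$ for (c), by (7);
- $2\exp(-4^j\delta^2/4\ell^2\tau)$ at level $j+1$, by (8) and (10).

All are as small as required when $\tau$ is small. Finally, (5) handles (a) for large $K$, since $\kappa_e\ge K/4$. ∎

Call a level-0 site *bad* if it is faulty. Call $b$ at level $j+1$ bad if it is faulty, or if $\mathcal N(b)$ contains two bad sites at distance at least 5. All other sites are *good*.

Unfolding this definition at a bad site of level $h$ gives a binary tree with faulty leaves. The descendants of a level-$j$ site stay within $2\lambda^j$ cells of the cube of cells it represents. The cubes of two siblings of level $j$ are at least $4\lambda^j$ apart. Hence the leaves are distinct.

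If $n_j$ leaves have level $j$, then $\sum_jn_j2^j=2^h$. Some $j$ must have $n_j2^j\ge2^{h-j-1}$, that is, $4^jn_j\ge2^{h-1}$. By Lemma 1, each tree occurs with probability at most $\eta^{2^{h-1}}$.

The number $W_h$ of possible trees obeys $W_0=1$ and $W_{h+1}\le1+\Lambda^2W_h^2$. So $W_h\le(2\Lambda^2)^{2^h}$. Away from the boundary of the box, it follows that

$$\mathbb P(\text{a given level-}h\text{ site is bad})\le p_h:=(2\Lambda^2\sqrt\eta)^{2^h}.\tag{11}$$

We fix $\eta$ so that $\Lambda\sum_hp_h\le1/16$.

### E. Good sites are magnetized

For a good $b$ of level $j+1$, let $V(b)$ be $\mathcal N(b)$ minus the smallest box containing its bad sites. This is a connected set of good sites. Define *cores* by $\mathcal C(y)=\{y\}$ at level 0, and by $\mathcal C(b)=\bigcup_{y\in V(b)}\mathcal C(y)$ at higher levels.

**Lemma 2.** *Let $b$ be good at level $j$.*

*(i) The spins $\mathbf S_y$, $y\in\mathcal C(b)$, are within $\Delta$ of each other.*

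*(ii) Suppose that $\nu\in\mathcal A$ satisfies $|\nu\cdot\mathbf S_y|\le1/2$ on $\mathcal C(b)$. Then $b$ is open for $\nu$, and $|\theta_j(b)-\theta_0(y)|\le\Lambda\delta\sum_{i<j}2^{-i}$ for all $y\in\mathcal C(b)$.*

*Proof.* Let $y$ be good at level 0, and let $e=(i,i')$ lie on a path at $y$. Choose an axis within $1/100$ of a unit normal to $\mathbf S_i$ and $\mathbf S_{i'}$. As (a) and (b) fail, $|a_e|\le\delta/\ell$.

The axial components of the two spins differ by at most $|\mathbf S_i-\mathbf S_{i'}|/100$, and so do their radii. Therefore $|\mathbf S_i-\mathbf S_{i'}|\le2\delta/\ell$, and all spins on paths at $y$ are within $2\delta$ of $\mathbf S_y$.

For an axis as in (ii), these links all have $r_ir_{i'}\ge1/4$. As (a) and (c) fail, $y$ is open. This settles $j=0$.

Assume the lemma at level $j$, and let $b$ be good at level $j+1$.

For (ii), all sites of $V(b)$ are open by induction. So $b$ is open and $V(b)\subset\mathcal N(b)\setminus X(b)$. Since $b$ is not faulty, (9) adds at most $\Lambda\delta2^{-j}$ to the angular error.

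For (i), we first get a rough bound. When $j\ge1$, adjacent sites $y,y'\in V(b)$ have overlapping cores, because $V(y)$ and $V(y')$ intersect. When $j=0$, their spins differ by at most $2\delta$. As $V(b)$ is connected, the spins of $\mathcal C(b)$ lie within $\Lambda\Delta=1/100$ of one of them, say $\mathbf m$.

Choose two axes within $1/100$ of an orthonormal pair perpendicular to $\mathbf m$. Both satisfy the hypothesis of (ii). For each, the azimuths on $\mathcal C(b)$ therefore differ by at most $4\Lambda\delta$.

On the cap of radius $1/100$ about $\mathbf m$, the gradients $\nu\times\mathbf S/|\nu\times\mathbf S|^2$ of the two azimuths are within $0.03$ of a fixed orthonormal pair perpendicular to $\mathbf m$. So the distance between two spins in the cap is at most twice the sum of their two azimuthal differences. This gives $16\Lambda\delta=\Delta$. ∎

*Proof of Theorem 1.* Take the largest $h$ with $7R\lambda^h\le L$. Take the level-$h$ site $b=(3,3,3)$, with the box placed at $[0,L)^3$. Then (11) applies to $b$ and to all sites descended from it.

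A cell $y$ in the cube of $b$ belongs to $\mathcal C(b)$ if $b$ is good and no ancestor of $y$, up to $b$, has a bad site in its set $\mathcal N$. By (11), this has probability at least $15/16$.

Two such cells $y,y'$ thus lie in $\mathcal C(b)$ with probability at least $7/8$. In that case $\mathbf S_y\cdot\mathbf S_{y'}\ge3/4$ by Lemma 2. Setting $\mathbf S_y=0$ for irregular cells, we obtain

$$[\langle\mathbf S_y\cdot\mathbf S_{y'}\rangle]\ge\tfrac78\cdot\tfrac34-\tfrac18>\tfrac12 .$$

There are $\lambda^{6h}$ ordered pairs $y,y'$, and all other correlations are nonnegative. The theorem follows with $c_0=\frac12(7R\lambda)^{-6}$. ∎

## V. Reentrant transition

We now turn to Model B. We show that thermal motion of the pairs makes every link ferromagnetic at intermediate temperatures. We then show that canted links disconnect the lattice at low temperatures.

### A. Intermediate temperatures

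The length $P$ of a sum of two uniform unit vectors has density $P/2$ on $[0,2]$. Integrating out one pair therefore gives, up to a constant factor,

$$g(c)=\int_0^2P\,e^{-\beta P^2/2}\,\frac{\sinh(\beta\epsilon Pd)}{\beta\epsilon Pd}\,dP,\qquad d^2=2-2c .$$

**Lemma 3.** *There is an absolute $\epsilon\in(0,1)$ such that, for $4\le T\le8$ and $\kappa=3\beta\epsilon^2/4$, all Taylor coefficients of $e^{\kappa c}g(c)$ at $c=0$ are positive.*

*Proof.* Put $\xi=(2\beta/3)^{1/2}P$ and $u^2=\kappa(1-c)$. Then $\xi$ ranges over $[0,\xi_0]$ with $\xi_0^2=8\beta/3\in[1/3,2/3]$, and

$$e^{\kappa(c-1)}g(c)\propto\int_0^{\xi_0}e^{-3\xi^2/4}\,e^{-u^2}\frac{\sinh2\xi u}{2u}\,d\xi=\sum_{j\ge0}\gamma_j\frac{\kappa^j(c-1)^j}{j!}.$$

By the generating function of the Hermite polynomials $H_l$,

$$\gamma_j=\int_0^{\xi_0}e^{-\xi^2/4}\psi_j\,d\xi,\qquad\psi_j=e^{-\xi^2/2}\,\frac{H_{2j+1}(\xi)}{H'_{2j+1}(0)}.$$

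These numbers do not depend on $\epsilon$.

With $\Omega=4j+3$, the function $\psi=\psi_j$ satisfies

$$\psi''+(\Omega-\xi^2)\psi=0,\qquad\psi(0)=0,\qquad\psi'(0)=1.$$

The quantity $\psi'^2+(\Omega-\xi^2)\psi^2$ has derivative $-2\xi\psi^2$. Hence $|\psi'|<1$ and $|\psi|\le(\Omega-1)^{-1/2}$ on $(0,1]$.

Let $f=e^{-\xi^2/4}/(\Omega-\xi^2)$. For $j\ge1$ it is strictly decreasing on $[0,1]$. Integration by parts gives

$$\gamma_j=-\int_0^{\xi_0}f\psi''\,d\xi=f(\xi_0)\{1-\psi'(\xi_0)\}+\int_0^{\xi_0}(-f')(1-\psi')\,d\xi .$$

So $0<\gamma_j\le2/\Omega$. For $j=0$ the same bounds follow directly from $\gamma_0=\int_0^{\xi_0}\xi e^{-3\xi^2/4}d\xi$.

Both $f'$ and $f''$ are $O(\Omega^{-1})$, so one more integration by parts gives $\int f'\psi'=O(\Omega^{-3/2})$. Thus

$$\Omega\gamma_j\ge1-e^{-\xi_0^2/4}-O(\Omega^{-1/2}).$$

For the finitely many $j$ not covered by this estimate, we use positivity and continuity in $\xi_0$. We obtain an absolute $c_1>0$ with $\gamma_j\ge c_1/(4j+3)$ for all $j$ and all $T\in[4,8]$.

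The coefficient of $c^l$ is therefore

$$\frac{\kappa^l}{l!}\sum_{i\ge0}\gamma_{l+i}\frac{(-\kappa)^i}{i!}\ \ge\ \frac{\kappa^l}{l!}\,\frac{c_1-2(e^\kappa-1)}{4l+3}.$$

Since $\kappa\le3\epsilon^2/16$, this is positive for small $\epsilon$. ∎

Because $k\kappa=6\beta J$, the direct coupling and the pairs of a link combine to give

$$e^{7\beta Jc}g(c)^k=e^{\beta Jc}\{e^{\kappa c}g(c)\}^k .$$

The second factor is admissible by Lemma 3. The bridge couplings are ferromagnetic, so their weights are admissible too. In a link with a vacant end, the pairs integrate to a constant.

For every sample and every $T\in[4,8]$, the corner, joint and bridge spins thus have a weight of the form (4), with

$$K=\beta J\ge k\epsilon^2/64 .$$

The pairs cannot cancel the magnetization. Given all other spins, their total moment has mean zero, owing to the signs $(-1)^\alpha$. By Jensen's inequality, dropping them can only lower $\langle|\sum x_i\mathbf S_i|^2\rangle$. The remaining correlations are nonnegative, and $N=O(L^3)$. Theorem 1 therefore gives

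$$\liminf_{L\to\infty}m_L^2>0\qquad\text{for }4\le T\le8,\quad x\ge x_-,\quad k\epsilon^2/64\ge K_0(x_-,n).\tag{12}$$

### B. Low and high temperatures

Integrate out the bridges and pairs of a link, and normalize the resulting weight. This gives a rotation-invariant Markov kernel on the sphere. Its eigenvalues $\mu_l$ are the averages of the Legendre polynomials $P_l(c)$, so $|\mu_l|\le1$.

As $T\to0$, the quantity $T\log(\text{weight})$ converges uniformly to $-E(c)$, up to a constant. For a canted link, (3) then shows that the density of $c$ tends to zero uniformly outside any neighborhood of $-1/2$.

Bernstein's inequality [19] states that $|P_l(c)|\le(2/\pi l)^{1/2}(1-c^2)^{-1/4}$ for $l\ge1$. Since $(2/\pi)^{1/2}(4/3)^{1/4}<0.86$, there is $T_{\rm R}>0$ such that canted links satisfy

$$|\mu_l|\le0.9\,l^{-1/2}\qquad(l\ge1,\ 0<T\le T_{\rm R}).$$

Along a chain the eigenvalues multiply. If the chain has at least 60 canted links, the normalized weight $W$ between its two corners obeys

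$$|W-1|\le\sum_{l\ge1}(2l+1)\,0.9^{60}\,l^{-30}<0.01 .\tag{13}$$

Given $x_-\le x_+<1$, choose $n\ge60$ so that, for all $x\in[x_-,x_+]$, a chain has fewer than 60 canted links with probability at most $0.08$. These events are independent for different chains.

We now define *active* chains:

- A chain with a vacant corner has constant weight and is inactive.
- Any other chain with fewer than 60 canted links is active.
- For the remaining chains write $W=0.99+(W-0.99)$. Given the corner spins, activate each independently with probability $(W-0.99)/W\le0.02$.

Any $l$ prescribed chains are then all active with probability at most $0.1^l$. Counting self-avoiding paths, two corners at graph distance $\mathsf d\ge1$ are actively connected with probability at most

$$\sum_{l\ge\mathsf d}6\cdot5^{l-1}\,0.1^l=2.4\cdot2^{-\mathsf d}.$$

Given the active chains, reversing all corner spins of a cluster preserves the law. Given the corner spins, different chains are independent, and the mean of a spin in a chain changes sign when both of its corners are reversed.

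Take two spins whose chains have their nearest corners at distance $\mathsf d\ge1$. They are uncorrelated unless one of the four pairs of corners is actively connected. Hence

$$\big[\,|\langle\mathbf S_i\cdot\mathbf S_j\rangle|\,\big]\le10\cdot2^{-\mathsf d}.\tag{14}$$

As $T\to\infty$, every link kernel tends uniformly to 1. So $|W-1|<0.01$ holds for all chains above some $T_{\rm P}$. The same argument, with no chain declared active in advance, proves (14) for $T\ge T_{\rm P}$.

## VI. Phase diagram

For Model A with $J_2\le0$, Theorem 1 applies with $n=1$ and $K=\beta J_1$. If $J_2=0$ and $x<x_{\rm p}$, spins in different clusters are uncorrelated and the mean cluster size is finite. This gives the exact ferromagnetic threshold of the nearest-neighbor model.

**Corollary.** *Model A with $J_2\le0$ has $\liminf m_L^2>0$ at all sufficiently low temperatures for every $x>x_{\rm p}$. For $J_2=0$ and $x<x_{\rm p}$, it has $m_L^2\to0$ at every temperature.*

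For Model B, choose $\epsilon$ by Lemma 3, $n$ as in Sec. V B, and then $k$ as in (12). Section III and Eqs. (12) and (14) give the following.

**Theorem 2.** *Let $x_{\rm p}<x_-\le x_+<1$. There are $n$, $k$ and temperatures $0<T_{\rm R}<4$ and $8<T_{\rm P}<\infty$ with these properties. At $x=1$, the ground state of Model B is ferromagnetic. For every $x\in[x_-,x_+]$:*

1. *For $T\ge T_{\rm P}$, correlations decay exponentially and $m_L^2=O(L^{-3})$.*
2. *For $4\le T\le8$, $\liminf_{L\to\infty}m_L^2>0$.*
3. *For $0<T\le T_{\rm R}$, correlations decay exponentially and $m_L^2=O(L^{-3})$, uniformly in $T$.*

The proof also shows why the magnetization disappears in this model. At intermediate temperatures the pairs are thermally disordered, and every link is ferromagnetic whatever its vacancies. On cooling, the pairs transmit their full antiferromagnetic coupling, and a single vacancy cants a link. A canted link fixes an angle but leaves an azimuth free, so a chain with many such links loses all memory of direction. This is a rigorous instance of the idea of Refs. [3,4] that local canting can destroy the ferromagnet on cooling.

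## VII. Conclusion

We have proved FM order in quenched dilute Heisenberg magnets down to the percolation threshold. We have also proved that site dilution and competing short-range bilinear exchange can produce a reentrant loss of that order in three dimensions.

Three limitations remain.

- Model B is a decorated lattice with large $n$ and $k$, and only two of its sublattices are diluted. Our argument does not apply to Eq. (1) with $J_2>0$, so the case $J_2=0.2J_1$ of Ref. [2] still rests on simulation.
- By (14), the cold phase of Model B has no spin glass order. The spin glass and mixed phases of Ref. [2] are not established here.
- We do not locate the transitions in the intervals $(T_{\rm R},4)$ and $(8,T_{\rm P})$.

Extending Theorem 1 to weights with sparse non-admissible factors would be the natural next step toward the simple cubic model.
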